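\documentclass[reqno,12pt]{article}

\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}

\numberwithin{equation}{section}

\newtheorem{Th}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{Prop}{Proposition}
\newtheorem{lem}{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\OK}{\mathcal{O}_{\K}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Sol}{\mathrm{Sol}}
\newcommand{\Span}{\mathrm{Span}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\bfy}{\mathbf{y}}
\newcommand{\eps}{\varepsilon}
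\renewcommand{\Re}{\mathrm{Re}\,}

\begin{document}

\title{Linear independence of periods of irreducible hypergeometric equations at a fixed algebraic point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Let $L$ be an irreducible hypergeometric operator of order $s$, with rational parameters of common denominator $q$, whose monodromy at $0$ has a unipotent Jordan block of size $r\geq 2$. This block gives $r$ solutions of $L$, normalized by Gamma factors, which are represented by Euler integrals.

Let $z$ be a non-zero algebraic number outside $[1,+\infty)$, and let $\K$ be a number field containing $z$. We show that the values at $z$ of these solutions and of their derivatives span a $\K$-vector space of dimension at least $c\,r/(\log r\,\log (qs))$, where $c>0$ depends only on $z$ and $[\K:\Q]$. The point $z$ need not be close to $0$. For the Dwork pencil of Calabi--Yau hypersurfaces of degree $q$, this gives $c\,q/(\log q)^2$ linearly independent numbers.

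The proof uses the tensor product of $L$ with the powers of the logarithm. This system has large rank, and it has many solutions whose values at $z$ involve no new number. We attach to it a Pad\'e approximation problem over $\K$, compute the rank of this problem by a zero estimate of Shidlovsky type, and bound its minors by means of the variation of the remainders across $[1,+\infty)$.
\end{abstract}

\section{Introduction}

A power series with algebraic coefficients is a $G$-function, in the sense of Siegel \cite{Siegel}, if it satisfies a linear differential equation over $\Qbar(x)$ and if the conjugates and the common denominator of its first $n$ coefficients grow at most geometrically with $n$. Basic examples are the hypergeometric series with rational parameters
\begin{equation}\label{eqF}
F(x)={}_sF_{s-1}\left[\begin{matrix} a_1,\ldots,a_s\\ b_2,\ldots,b_s\end{matrix};x\right]
=\sum_{n=0}^\infty \frac{(a_1)_n\cdots(a_s)_n}{(b_1)_n\cdots(b_s)_n}\,x^n,\qquad b_1=1,
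\end{equation}
where $(a)_n=a(a+1)\cdots(a+n-1)$. With $\theta=x\frac{\dd}{\dd x}$, this series is annihilated by
\begin{equation}\label{eqL}
L=\prod_{k=1}^s(\theta+b_k-1)-x\prod_{k=1}^s(\theta+a_k).
\end{equation}
The operator $L$ is irreducible when no difference $a_k-b_{k'}$ is an integer.

The known linear independence results for the values of such functions at an algebraic point $z$ are mainly of three kinds. The theorems of Galochkin \cite{Galochkin}, Bombieri \cite{Bombieri} and the Chudnovskys \cite{Chudnovsky} apply to very general $G$-functions, and explicit versions for \eqref{eqF} are due to David, Hirata-Kohno and Kawashima \cite{DHK}. They require $z$ to be very close to $0$ in terms of the equation, so they give nothing when $z$ is fixed and $s$ is large. W\"ustholz's theorem \cite{Wustholz} holds at every algebraic point, but it concerns integrals of $1$-forms; see \cite{Wolfart} for its application to ${}_2F_1$.

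Results of the third kind go back to Ball and Rivoal \cite{BR}. Here $z$ is fixed, and one bounds from below the dimension of the space spanned by a large family of values. For the first $s$ polylogarithms, a lower bound of order $\log s$ is proved in \cite{Marcovecchio}. Fischler and Rivoal \cite{FR1,FR2} obtained the same order for the iterated primitives of any non-polynomial $G$-function, inside and outside its disk of convergence. Fischler \cite{Fischler} reached the order $\sqrt{s/\log s}$ for odd zeta values and polylogarithms; see also \cite{Mistiaen}. In these theorems the differential equation is built from a fixed one by repeated integration, so that it is highly reducible.

This leaves open the corresponding problem for \emph{irreducible} equations: at a fixed algebraic point, do the solutions of \eqref{eqL} take many linearly independent values when $s$ is large? We know of no published result in this direction, even for the Picard--Fuchs equation of the Dwork pencil. In this paper we give a positive answer whenever the monodromy at $0$ has a large unipotent block.

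\bigskip

Throughout the paper, $r$ and $s$ are integers with $2\leq r\leq s$. The parameters $a_k$, $b_k$ are rational numbers with common denominator $q$, such that
\begin{equation}\label{eqhyp}
0<a_k<1\leq b_k<2,\qquad a_k-b_{k'}\notin\Z \quad (1\leq k,k'\leq s),\qquad b_1=\cdots=b_r=1.
\end{equation}
The inequalities only select a representative of each parameter modulo $\Z$. On $[0,1]^s$ we consider the function $\tau=t_1\cdots t_s$ and the probability measure
$$
\dd\mu=\prod_{k=1}^s\frac{\Gamma(b_k)}{\Gamma(a_k)\Gamma(b_k-a_k)}\,t_k^{a_k-1}(1-t_k)^{b_k-a_k-1}\,\dd t_k .
$$
Its moments are
$$
m(u)=\int\tau^u\,\dd\mu=\prod_{k=1}^s\frac{\Gamma(u+a_k)\Gamma(b_k)}{\Gamma(a_k)\Gamma(u+b_k)} .
$$
Let $\calD=\C\setminus[1,+\infty)$. Given $z\in\calD$ and $\lambda\in\C$, we put
\begin{equation}\label{eqomega}
\omega_{i,j}=\int_{[0,1]^s}\frac{(\lambda+\log\tau)^j}{(1-z\tau)^{i+1}}\,\dd\mu ,\qquad 0\leq i<s,\quad 0\leq j<r.
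\end{equation}
In particular $\omega_{0,0}=F(z)$.

\begin{Th}\label{thmain}
Let $z\in\calD$ be a non-zero algebraic number. There is a constant $c(z)\geq0$, depending only on $z$, with the following property. For all parameters satisfying \eqref{eqhyp}, any $\lambda\in\C$ and any number field $\K\subset\C$ containing $z$,
$$
\dim_\K\Span_\K\{\omega_{i,j}:\ 0\leq i<s,\ 0\leq j<r\}\ \geq\ \frac{r}{1700\,[\K:\Q]\,(\log r)\,\big(\log(qs)+c(z)\big)} .
$$
\end{Th}

The link with \eqref{eqL} is the following (see \S\ref{subsecsol}). The functions
$$
\frac{\partial^j}{\partial\eps^j}\Big(\sum_{n=0}^\infty m(n+\eps)x^{n+\eps}\Big)\Big|_{\eps=0},\qquad 0\leq j<r,
$$
are the Frobenius solutions of $L$ for the exponent $0$, normalized by Gamma factors. If $\lambda=\log z$, the space in Theorem \ref{thmain} is the one spanned by the values at $z$ of these solutions and of their derivatives. If moreover $r=s$, that is, if the monodromy at $0$ is maximally unipotent, these values are the entries of a fundamental matrix of $L$. When $q$ is bounded by a fixed power of $s$, the lower bound is then the order of the equation, up to a factor $O((\log s)^2)$.

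For instance, take $r=s=q-1$ and $a_k=k/q$. Then $L$ is the Picard--Fuchs operator of the holomorphic form on the Dwork pencil $X_1^q+\cdots+X_q^q=q\psi X_1\cdots X_q$, in the variable $x=\psi^{-q}$. Gauss' multiplication formula gives $m(u)=q^{-qu}A_q(u)$ with
$$
A_q(u)=\frac{\Gamma(qu+1)}{\Gamma(u+1)^q}.
$$
Choosing $\lambda=q\log q$ and expanding \eqref{eqomega} in powers of $z$, we obtain the following statement.

\begin{coro}\label{cordwork}
Let $z$ be an algebraic number with $0<|z|<1$. There exists $c>0$, depending only on $z$, such that for any $q\geq3$ at least $c\,q/(\log q)^2$ of the numbers
$$
\sum_{n=0}^\infty n^i A_q^{(j)}(n)\Big(\frac{z}{q^q}\Big)^n,\qquad 0\leq i,j\leq q-2,
$$
are linearly independent over $\Q(z)$.
\end{coro}

Since the field $\K$ is arbitrary, Theorem \ref{thmain} also bounds the degree from below in case the ratios of these numbers are algebraic.

\begin{coro}\label{cordegree}
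In the setting of Theorem \ref{thmain}, the field generated by $z$ and by the ratios of the non-zero numbers $\omega_{i,j}$ has degree (possibly infinite) at least $r/\big(1700(\log r)(\log(qs)+c(z))\big)$ over $\Q$.
\end{coro}

One expects the $rs$ numbers \eqref{eqomega} to be linearly independent over $\Qbar$ for most $z$. We do not prove this, and we do not prove that any specific ratio of them is irrational. Our method needs the logarithmic solutions, so it says nothing about $F$ and its derivatives alone.

\bigskip

Let us describe the proof. Denote by $d$ the dimension to be estimated. Suppose we have $\sigma$ independent solutions of a differential system, whose values at $z$ have coordinates in the span of the $\omega_{i,j}$. They lie in a space of solutions which is defined over $\K$ and has dimension at most $\sigma d$. We consider the Pad\'e approximation problem at $z$ attached to this larger space, with polynomials of degree less than $n$. Its matrix has entries in $\K$. Suppose also that the variations across the cut of the $\sigma$ original remainders are all multiples of a single function. Then about $\sigma n/2$ singular values of the matrix are very small. If the rows are essentially independent, the product formula gives a lower bound for $d$ of order $\sigma$, up to logarithms.

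The rows can be independent only if the system has rank larger than $\sigma d$. With $L$ itself, this limits the argument to a bound of order $\sqrt s$. We use instead the tensor product of $L$ with $1,\log x,\ldots,(\log x)^{J-1}$. It has rank $sJ$, and because of the unipotent block it still has about $r/2$ solutions of the required kind. The irreducibility of $L$ ensures that this tensor product does not split, which is what the zero estimate needs.

Several ingredients come from earlier work. In \cite{Fischler}, Fischler obtains many linear forms by shifting the weight of the polylogarithms and by taking Taylor coefficients of order larger than the degree, whose denominators are only $s^{O(n)}$; we do the same with the solutions of $L$. Lemma \ref{lemden} is an estimate of the type proved by Dwork and Robba \cite{DR}. The zero estimate is Shidlovsky's determinant argument \cite[Chapter 3]{Shidlovsky}, used with several solutions and several points as in \cite{BB}. Variations of Pad\'e remainders, and solutions whose remainder vanishes identically, are both studied in \cite{FR2}. Finally, we estimate a determinant rather than a linear form, as in Laurent's method \cite{Laurent} and in the proofs by Hankel determinants \cite{Zudilin,Fauzan,FLSZ}.

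\bigskip

The text is organized in four further sections. In \S\ref{secsys} we study the solutions of $L$, introduce the twisted systems and bound their denominators. In \S\ref{secpade} we set up the Pad\'e approximation problem and estimate its rank (Proposition \ref{proprank}). In \S\ref{secana} we show that its matrix is very close to a matrix of smaller rank (Proposition \ref{propana}). These two facts are confronted in \S\ref{secfin}, where Theorem \ref{thmain} is proved.

\section{The hypergeometric equation and its logarithmic twists}\label{secsys}

This section contains the properties of the differential systems that we need; none of them involves the dimension $d$. We fix $z$, $\lambda$ and parameters as in Theorem \ref{thmain}. We write $[\eps^j]f$ for the coefficient of $\eps^j$ in a power series $f$, and $\ii=\sqrt{-1}$.

We shall use three classical facts, for which we refer to \cite[\S\S2--3]{BH}.
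\begin{itemize}
\item[(H1)] The operator $L$ is Fuchsian, with singularities $0$, $1$, $\infty$. Its exponents are the numbers $1-b_k$ at $0$ and the numbers $a_k$ at $\infty$.
\item[(H2)] Since $a_k-b_{k'}\notin\Z$ for all $k,k'$, the monodromy representation of $L$ is irreducible.
\item[(H3)] If $M_1$ is the local monodromy at $1$, then $M_1-\Id$ has rank at most $1$.
\end{itemize}

\subsection{Solutions and their variation across the cut}\label{subsecsol}

For $x\in\calD$ and $|\eps|<\min_k a_k$, let
$$
\Phi(x,\eps)=\int\frac{e^{\eps(\lambda+\log\tau)}}{1-x\tau}\,\dd\mu .
$$
This function is holomorphic, and $\Phi(x,0)$ is the continuation of $F$ to $\calD$. For $0\leq i<s$ and $0\leq j<r$ we put
$$
f_{i,j}(x)=[\eps^j]\big(q(\theta+\eps)\big)^i\Phi(x,\eps),\qquad y_j(x)=[\eps^j]\,(x/z)^\eps\,\Phi(x,\eps).
$$
The functions $f_{i,j}$ are holomorphic on $\calD$. The functions $y_j$ are defined near $z$, using the branch of $\log(x/z)$ that vanishes at $z$. We denote by $\Sol$ the space of solutions of $L$ near $z$.

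\begin{lem}\label{lemsol}
\begin{enumerate}
\item[$(i)$] The functions $y_0,\ldots,y_{r-1}$ are linearly independent elements of $\Sol$. Each number $(q\theta)^iy_j(z)$, with $i<s$ and $j<r$, is a $\Q$-linear combination of the numbers \eqref{eqomega}.
\item[$(ii)$] Each $f_{i,j}$ has an analytic continuation across $(1,+\infty)$ from either side. On $\calD$ it is bounded as $x\to\infty$, and it is bounded by a power of $1/|x-1|$ as $x\to1$.
\item[$(iii)$] For $x>1$, let $V(x)=F(x+\ii0)-F(x-\ii0)$. Then
\begin{equation}\label{eqjump}
f_{i,j}(x+\ii0)-f_{i,j}(x-\ii0)=\frac{(\lambda-\log x)^j}{j!}\,(q\theta)^iV(x).
\end{equation}
Moreover $LV=0$, and there exists $\gamma\in\C$ such that $(x-1)^{-\gamma}V(x)$ extends holomorphically to the disk $|x-1|<1$.
\end{enumerate}
\end{lem}

\begin{proof}
For $|x|<1$ we have $x^\eps\Phi(x,\eps)=e^{\lambda\eps}\sum_{n\geq0}m(n+\eps)x^{n+\eps}$. Since
$$
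m(u)\prod_k(u+b_k-1)=m(u-1)\prod_k(u-1+a_k),
$$
we get
$$
L\big(x^\eps\Phi(x,\eps)\big)=e^{\lambda\eps}m(\eps)\,x^\eps\prod_{k=1}^s(\eps+b_k-1).
$$
The right hand side is divisible by $\eps^r$. Hence, for any local branch of $\log x$, the coefficients of $1,\eps,\ldots,\eps^{r-1}$ in $x^\eps\Phi(x,\eps)$ are solutions of $L$, and so are $y_0,\ldots,y_{r-1}$. Continued along the segment from $z$ to $0$, the function $y_j$ becomes a polynomial of degree $j$ in $\log x$, with coefficients holomorphic at $0$ and leading coefficient $F/j!$. This gives the linear independence. Next, $(q\theta)^iy_j(z)=f_{i,j}(z)$, and
$$
\theta(1-x\tau)^{-i}=i(1-x\tau)^{-i-1}-i(1-x\tau)^{-i}.
$$
So the numbers $f_{i,j}(z)$ and $\omega_{i,j}$ are related by an invertible triangular matrix with rational entries. This proves $(i)$.

We have $f_{i,j}=[\eps^j]\,x^{-\eps}(q\theta)^i(x^\eps\Phi)$. Thus $f_{i,j}$ is locally a polynomial in $\log x$ whose coefficients have the form $(q\theta)^iy$ with $Ly=0$. Assertion $(ii)$ follows from (H1), because all the $a_k$ are positive.

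To prove $(iii)$, take the principal branch of the logarithm and note that for $j\geq1$,
$$
[\eps^j]\,e^{-\lambda\eps}x^\eps\Phi(x,\eps)=\frac1{j!}\int\frac{(\log(x\tau))^j}{1-x\tau}\,\dd\mu .
$$
The function $(\log w)^j/(1-w)$ is holomorphic on $\Re w>0$, where it is $O(1+|\log w|^j)$. Hence this integral is holomorphic on the whole half-plane $\Re x>0$. Therefore the jump of $x^\eps\Phi(x,\eps)$ across $(1,+\infty)$, computed coefficientwise in $\eps$, is $e^{\lambda\eps}V(x)$. Applying $x^{-\eps}(q\theta)^i$ gives \eqref{eqjump}.

Finally $V$ is a solution of $L$ which lies in the image of $M_1-\Id$. This image is stable under $M_1$ and has dimension at most $1$ by (H3), so $M_1V$ is a multiple of $V$. Since $1$ is a regular singularity, the last assertion follows.
\end{proof}

\subsection{The twisted systems}\label{subsectwist}

For $y\in\Sol$, the vector $\big((q\theta)^iy\big)_{0\leq i<s}$ satisfies $q\theta Y=C(x)Y$, where $C(x)$ is the companion matrix of
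$$
\frac1{1-x}\Big(\prod_{k=1}^s(X+qb_k-q)-x\prod_{k=1}^s(X+qa_k)\Big).
$$
The entries of $(1-x)C(x)$ belong to $\Z[x]$ and have degree at most $1$.

Let $1\leq J\leq s$, and let $\beta$ be an indeterminate. To any $\bfy\in\Sol\otimes\C[\beta]/(\beta^J)$ we attach the vector $Y=Y(\bfy)$ with the $sJ$ coordinates
\begin{equation}\label{eqY}
Y_{i,p}(x)=[\beta^p]\,(x/z)^{-\beta}(q\theta)^i\bfy(x),\qquad 0\leq i<s,\quad 0\leq p<J.
\end{equation}
We also write $\beta$ for the nilpotent matrix of multiplication by $\beta$. With $D=q\,x(1-x)\frac{\dd}{\dd x}$, the vector $Y$ satisfies
\begin{equation}\tag{$\Sigma_J$}
DY=B(x)Y,\qquad B(x)=(1-x)\big(C(x)\otimes\Id-q\,\Id\otimes\beta\big).
\end{equation}
The entries of $B(x)$ belong to $\Z[x]$ and have degree at most $1$. The map $\bfy\mapsto Y(\bfy)$ is injective, so it is an isomorphism onto the space of solutions of $(\Sigma_J)$ near $z$. If $1\leq J'\leq J$, deleting the coordinates with $p\geq J'$ turns a solution of $(\Sigma_J)$ into a solution of $(\Sigma_{J'})$; we call this \emph{truncation}.

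Given a row vector $P=(P_{i,p})$ of polynomials and a solution $Y$, the corresponding \emph{remainder} is the function $PY=\sum_{i,p}P_{i,p}Y_{i,p}$.

\begin{lem}\label{lemcyclic}
Assume that $P_{i,J-1}\neq0$ for some $i$. Then $PY\neq0$ for every non-zero solution $Y$ of $(\Sigma_J)$.
\end{lem}

\begin{proof}
Let $W$ be the space of all $\bfy$ such that $PY(\bfy)=0$, and suppose that $W\neq0$. Consider a loop in $\C\setminus\{0,1\}$ based at $z$, with winding number $w$ around $0$, and let $g$ be its action on $\Sol$. Continuation along this loop changes $Y(\bfy)$ into $Y(e^{-2\pi\ii w\beta}g\bfy)$. Hence $W$ is stable under $\bfy\mapsto e^{-2\pi\ii w\beta}g\bfy$.

Let $p$ be the largest integer such that $W$ contains a non-zero multiple of $\beta^p$, and let $W'\subset W$ be the subspace of multiples of $\beta^p$. The map $[\beta^p]:W'\to\Sol$ is injective by the choice of $p$, and its image is stable under monodromy. By (H2) it is bijective.

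If $p=J-1$, then $\sum_iP_{i,J-1}(q\theta)^iy=0$ for every $y\in\Sol$. This is impossible, since a non-zero operator of order less than $s$ cannot have $s$ independent solutions.

If $p\leq J-2$, the elements of $W'$ can be written as $\beta^py+\beta^{p+1}\varphi(y)+\cdots$, where $y$ runs through $\Sol$ and $\varphi$ is an endomorphism of $\Sol$. The stability of $W'$ gives $\varphi g=g\varphi-2\pi\ii w\,g$, that is,
$$
g^{-1}\varphi g-\varphi=-2\pi\ii w\,\Id .
$$
For a loop with $w=1$, taking traces gives a contradiction.
\end{proof}

\subsection{Denominators}\label{subsecden}

Define matrices $T_k(x)$ by requiring that
$$
\frac{(x(1-x))^k}{k!}\,Y^{(k)}(x)=T_k(x)Y(x)
$$
for all solutions $Y$ of $(\Sigma_J)$. What matters in the next lemma is that the bound depends only logarithmically on $s$ and $q$.

\begin{lem}\label{lemden}
The entries of $T_k$ are polynomials of degree at most $k$ with rational coefficients. There is an absolute constant $c_0\geq0$ with the following property: for every integer $M$ large enough in terms of $q$ and $s$, the coefficients of $T_0,\ldots,T_M$ have a common denominator $\delta_M$ with
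$$
\log\delta_M\leq\big(2\log(qs)+c_0\big)M .
$$
\end{lem}

\begin{proof}
We have $T_0=\Id$ and
$$
(k+1)T_{k+1}=x(1-x)T_k'-k(1-2x)T_k+q^{-1}T_kB .
$$
Hence $q^kk!\,T_k$ has entries in $\Z[x]$, of degree at most $k$. This bound is too weak for the primes that are small compared with $M$, so we prove a second one. Let $\ell>q$ be a prime, let $v_\ell$ be the $\ell$-adic valuation, and put $w=\lfloor\log(q(M+1))/\log\ell\rfloor$. We claim that
\begin{equation}\label{eqclaim}
\text{for $k\leq M$, all coefficients of $T_k$ have valuation at least $-3s^2w$.}
\end{equation}

We first write down a fundamental matrix at $0$. Put $c_n(u)=\prod_k(a_k+u)_n/(b_k+u)_n$, so that $L\big(\sum_nc_n(u)x^{n+u}\big)=x^u\prod_k(u+b_k-1)$. Let $H_0(x)$ be the $s\times s$ matrix with entries
$$
[\eps^j]\sum_{n\geq0}\big(q(n+u+\eps)\big)^ic_n(u+\eps)\,x^n .
$$
Here $0\leq i<s$ is the row index. The columns are indexed by the pairs $(u,j)$, where $u$ is one of the exponents $1-b_k$ and $j\geq0$ is less than its multiplicity. By \eqref{eqhyp}, for $0\leq\nu<M$ the integers $q(a_k+u+\nu)$ and $q(b_k+u+\nu)$ are non-zero and at most $q(M+1)$ in absolute value. In particular $H_0$ is well defined.

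Up to powers of $q$ in its columns, $H_0(0)$ is a confluent Vandermonde matrix whose nodes $qu$ are integers in $(-q,0]$. So its determinant is an $\ell$-adic unit. It follows that $(\Sigma_J)$ has the fundamental matrix $H(x)x^{\calN}$, where $H=H_0\otimes\Id$ and $\calN$ is block diagonal. Each block of $\calN$ has the form $u\,\Id+\calN_u$, with $\calN_u$ an integer matrix such that $\calN_u^{2s}=0$. Write $H=\sum_nH^{[n]}x^n$. Since $x^k\frac{\dd^k}{\dd x^k}=k!\binom{\theta}{k}$, we obtain
\begin{equation}\label{eqTk}
T_k=(1-x)^k\Big(\sum_{n\geq0}H^{[n]}\binom{n+\calN}{k}x^n\Big)H(x)^{-1}.
\end{equation}
As $\deg T_k\leq M$, it suffices to bound the three kinds of factors in \eqref{eqTk} modulo $x^{M+1}$.

Let $n\leq M$. If $y$ is one of the numbers $a_k+u$ or $b_k+u$, then
$$
v_\ell\big((y)_n\big)=\sum_{e=1}^{w}\#\{0\leq\nu<n:\ v_\ell(y+\nu)\geq e\},
$$
and each term of this sum is $\lfloor n/\ell^e\rfloor$ or $\lfloor n/\ell^e\rfloor+1$. Hence $v_\ell(c_n(u))\geq-sw$. Moreover $c_n(u+\ell^w\eps)/c_n(u)$ is a product of factors $(1+\ell^w\eps/(y+\nu))^{\pm1}$, which are power series with $\ell$-integral coefficients. Therefore the entries of $H^{[n]}$ have valuation at least $-2sw$.

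Liouville's formula for the Wronskian gives $\det H_0(x)=\det H_0(0)\,(1-x)^{\sum_k(b_k-1-a_k)}$. This series and its inverse have $\ell$-integral coefficients. By Cramer's rule, the coefficients of $H^{-1}$ up to order $M$ have valuation at least $-2s(s-1)w$.

Finally,
$$
\binom{n+u+X}{k}=\binom{n+u}{k}+\sum_{j=1}^k(-1)^{j-1}\binom{n+u}{k-j}\frac Xj\prod_{\nu=1}^{j-1}\Big(1-\frac X\nu\Big).
$$
The binomial coefficients on the right are $\ell$-integral, so the coefficient of $X^e$ has valuation at least $-ew$. Hence the entries of $\binom{n+\calN}{k}$ have valuation at least $-2sw$. Since $2s+2s(s-1)+2s\leq3s^2$, the claim \eqref{eqclaim} follows.

We may therefore take $\delta_M=q^M\prod_\ell\ell^{e_\ell}$, with $e_\ell=3s^2w$ if $q<\ell\leq M/s^2$, and $e_\ell=v_\ell(M!)\leq M/(\ell-1)$ for the other primes. Then
$$
\log\delta_M\leq M\log q+M\sum_{\ell\leq q}\frac{\log\ell}{\ell-1}+3s^2\,\pi(M/s^2)\log(q(M+1))+M\sum_{M/s^2<\ell\leq M}\frac{\log\ell}{\ell-1},
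$$
where $\pi$ is the prime counting function. By Mertens' theorem the two sums are $\log q+O(1)$ and $2\log s+O(1)$. By Chebyshev's theorem the third term is $O(M)$ when $M$ is large enough. All three implied constants are absolute, and the lemma follows.
\end{proof}

\section{A Pad\'e approximation problem over $\K$}\label{secpade}

We now bring in the linear relations between the numbers \eqref{eqomega}. They allow us to define a matrix with entries in $\K$, whose rank we then estimate.

From now on $n$ is an integer that tends to infinity. The constants implied by $O(\cdot)$, and the quantities $o(\cdot)$, may depend on all the other data.

\subsection{Notation and statement}\label{subsecnot}

Let $E$ be the $\K$-vector space spanned by the numbers \eqref{eqomega}, and let $\xi_1,\ldots,\xi_d$ be a basis of $E$. We have $d\geq1$ by Lemma \ref{lemsol}, since $y_0$ is a non-zero solution and $z$ is an ordinary point of $L$. The inequality of Theorem \ref{thmain} is therefore obvious if $r<64$, and it is also obvious if $d>s/3$. So we assume that
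\begin{equation}\label{eqreduc}
r\geq64\qquad\text{and}\qquad d\leq s/3 .
\end{equation}
Put $\sigma=\lceil r/2\rceil$, so that $\sigma\geq32$ and $2\sigma-2\leq r-1$.

Let $1\leq J\leq\sigma$, and let $\alpha$ be a second indeterminate. For $0\leq e<\sigma$, we put
\begin{equation}\label{eqye}
\bfy_e=[\alpha^e]\,(x/z)^{\alpha+\beta}\,\Phi(x,\alpha+\beta)\bmod\beta^J=\sum_{p=0}^{J-1}\binom{e+p}{p}y_{e+p}\,\beta^p .
\end{equation}
Since $e+p\leq r-1$, Lemma \ref{lemsol} $(i)$ shows that $Y^{\{e\}}=Y(\bfy_e)$ is a solution of $(\Sigma_J)$. These $\sigma$ solutions are linearly independent, because $Y^{\{e\}}_{0,0}=y_e$. Their coordinates at $z$ are
$$
Y^{\{e\}}_{i,p}(z)=\binom{e+p}{p}(q\theta)^iy_{e+p}(z)\in E .
$$
So we can write, in a unique way,
$$
Y^{\{e\}}(z)=\sum_{l=1}^d\xi_l\,\mathbf{v}_{e,l}\qquad\text{with }\mathbf{v}_{e,l}\in\K^{sJ}.
$$
Let $\calZ_J$ be the complex vector space spanned by the solutions of $(\Sigma_J)$ whose values at $z$ are the vectors $\mathbf{v}_{e,l}$, and let $N_J=\dim\calZ_J$. By construction:
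\begin{itemize}
\item $\calZ_J$ contains $Y^{\{0\}},\ldots,Y^{\{\sigma-1\}}$, and $N_J\leq\sigma d$;
\item for $1\leq J'\leq J$, truncation maps $\calZ_J$ onto $\calZ_{J'}$.
\end{itemize}

We now \emph{fix $J\in\{1,\ldots,\sigma\}$ so that $sJ-3N_J$ is as large as possible}, and we write $N=N_J$. Comparing with the value at $J=\sigma$ and using \eqref{eqreduc}, we get
\begin{equation}\label{eqpos}
sJ-3N\geq s\sigma-3\sigma d\geq0 .
\end{equation}
Choose a basis $Z_1,\ldots,Z_N$ of $\calZ_J$ such that the vectors $Z_1(z),\ldots,Z_N(z)$ have coordinates in the ring of integers $\OK$.

Let $\calP_n$ be the space of row vectors $P=(P_{i,p})_{i<s,\,p<J}$ of complex polynomials of degree less than $n$. It has dimension $sJn$. Our Pad\'e approximation problem is given by the linear map
$$
\calM_n:\calP_n\longrightarrow\big(\C[x]/(x-z)^{3n}\big)^N,\qquad P\longmapsto(PZ_1,\ldots,PZ_N).
$$
On both sides we use as coordinates the coefficients of the powers of $x-z$, and we denote by $\|\cdot\|$ the corresponding Hermitian norms and operator norms. Thus $\calM_n$ is a matrix with $3nN$ rows. Each of its entries is either $0$ or a Taylor coefficient at $z$, of order less than $3n$, of a coordinate of some $Z_l$. In particular these entries belong to $\K$.

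\begin{Prop}\label{proprank}
We have $\rk\calM_n\geq3nN-O(1)$.
\end{Prop}

\subsection{Proof of Proposition \ref{proprank}}

Let $k_0$ be the dimension of the kernel of $\calM_n$. We have to prove that
\begin{equation}\label{eqker}
k_0\leq(sJ-3N)n+O(1).
\end{equation}
If $k_0=0$ this follows from \eqref{eqpos}, so we assume that $k_0\geq1$.

Fix a point $z'\in\C\setminus\{0,1,z\}$, and a solution $Y^*$ of $(\Sigma_J)$ near $z'$ such that $Y^*_{0,0}(z')=1$. By linear algebra, the kernel of $\calM_n$ contains an element $P\neq0$ such that
$$
\ord_{z'}(PY^*)\geq k_0-1 .
$$
Let $J'\geq1$ be the least integer such that $P_{i,p}=0$ whenever $p\geq J'$, and put $m'=sJ'$. We view $P$ as a row vector of length $m'$ and work with the system $(\Sigma_{J'})$, whose matrix we still denote by $B$. Since truncation maps $\calZ_J$ onto $\calZ_{J'}$, we have $\ord_z(PY)\geq3n$ for every $Y\in\calZ_{J'}$. The truncation of $Y^*$ is a non-zero solution of $(\Sigma_{J'})$, with the same remainder as $Y^*$.

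Define $P^{[0]}=P$ and $P^{[k+1]}=DP^{[k]}+P^{[k]}B$. Then $P^{[k]}$ is a vector of polynomials of degree less than $n+k$, and $P^{[k]}Y=D^k(PY)$ for every solution $Y$. Let $\Delta(x)$ be the determinant of the matrix with rows $P^{[0]},\ldots,P^{[m'-1]}$. It is a polynomial of degree at most $m'n+O(1)$. For any basis $Y_1,\ldots,Y_{m'}$ of local solutions at an ordinary point,
\begin{equation}\label{eqwronsk}
\Delta\cdot\det(Y_1,\ldots,Y_{m'})=\det\big(D^k(PY_l)\big)_{0\leq k<m',\ 1\leq l\leq m'},
\end{equation}
and $\det(Y_1,\ldots,Y_{m'})$ does not vanish at that point.

By Lemma \ref{lemcyclic}, applied with $J'$, the remainders $PY_1,\ldots,PY_{m'}$ near $z$ are linearly independent over $\C$. The right hand side of \eqref{eqwronsk} is their Wronskian times a power of $q\,x(1-x)$. Hence $\Delta\neq0$.

At $z$, we use \eqref{eqwronsk} with a basis that contains a basis of $\calZ_{J'}$. This gives
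$$
\ord_z\Delta\geq N_{J'}(3n-m').
$$
At $z'$, we use a basis that contains the truncation of $Y^*$. This gives
$$
\ord_{z'}\Delta\geq k_0-1-m'.
$$
Comparing with the degree of $\Delta$, we find $k_0\leq(sJ'-3N_{J'})n+O(1)$. By the choice of $J$, this implies \eqref{eqker}. \qed

\section{Analytic estimate}\label{secana}

Here we use the fact that $\calZ_J$ contains the particular solutions $Y^{\{e\}}$. Let
$$
\eta=\inf_{x\geq1}\frac{|x-z|}{x},\qquad \rho=\frac12\min_{\tilde z}\min\big(1,|\tilde z|,|1-\tilde z|\big),\qquad \Theta=\frac{1+|z|}{(\rho\eta)^3},
$$
where $\tilde z$ runs through the conjugates of $z$ over $\Q$. These quantities depend only on $z$, and $0<\eta,\rho\leq1$.

Let $h$ be the largest integer such that $8(h+4)2^h\leq\sigma$, and put $U=2^h$. We have $h\geq0$ because $\sigma\geq32$. Moreover $2^{h+5}\leq\sigma\leq r$ and $r/2\leq\sigma<16(h+5)U$, so that
\begin{equation}\label{eqU}
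U\geq\frac{r\log2}{32\log r}.
\end{equation}

\begin{Prop}\label{propana}
There is a complex matrix $\calM_n'$ such that
$$
\rk\calM_n'\leq3nN-\frac{\sigma n}2+O(1)\qquad\text{and}\qquad\|\calM_n-\calM_n'\|\leq\Theta^ne^{-Un+o(n)} .
$$
\end{Prop}

We prove this proposition in \S\ref{subsecproofana}, after two preliminary steps.

\subsection{An integral representation}

For $P\in\calP_n$, define functions $R_0,\ldots,R_{\sigma-1}$ near $z$ by
\begin{equation}\label{eqR}
\sum_{e=0}^{\sigma-1}R_e(x)\alpha^e\equiv(x/z)^{-\alpha}\sum_{e=0}^{\sigma-1}PY^{\{e\}}(x)\,\alpha^e\pmod{\alpha^\sigma}.
\end{equation}
By \eqref{eqY} and \eqref{eqye}, the powers of $x/z$ cancel out, and
\begin{align*}
R_e(x)&=\sum_{i,p}P_{i,p}(x)\,[\alpha^e\beta^p]\big(q(\theta+\alpha+\beta)\big)^i\Phi(x,\alpha+\beta)\\
&=\sum_{i,p}\binom{e+p}{p}P_{i,p}(x)f_{i,e+p}(x).
\end{align*}
So $R_e$ is holomorphic on $\calD$. By \eqref{eqjump}, its jump at a point $x>1$ is
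$$
\frac{(\lambda-\log x)^e}{e!}\,G_P(x),\qquad\text{where}\qquad G_P(x)=\sum_{i,p}P_{i,p}(x)\frac{(\lambda-\log x)^p}{p!}(q\theta)^iV(x).
$$
The essential point is that $G_P$ \emph{does not depend on $e$}.

Fix an integer $c\geq0$ such that all functions $(x-1)^cf_{i,j}(x)$ are bounded near $1$ on $\calD$, and such that $\gamma_0=\gamma-s+c$ has non-negative real part; here $\gamma$ is given by Lemma \ref{lemsol}. Assume that all $P_{i,p}$ are divisible by $(x-1)^c$. Then $R_e$ is bounded near $1$, and $R_e(x)=O(|x|^{n-1})$ at infinity for fixed $P$. Let $R_{e,\nu}(P)$ be the coefficient of $(x-z)^\nu$ in the Taylor expansion of $R_e$. Moving the contour in Cauchy's formula onto the two sides of the cut, we obtain for $\nu\geq2n$:
\begin{equation}\label{eqcauchy}
R_{e,\nu}(P)=\frac1{2\pi\ii}\int_1^{+\infty}\frac{(\lambda-\log x)^e}{e!}\,\frac{G_P(x)}{(x-z)^{\nu+1}}\,\dd x .
\end{equation}

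\subsection{A subspace on which the variation is small}

\begin{lem}\label{lemsmall}
There is a subspace $\calW_n\subset\calP_n$, of codimension at most $\sigma n/2+O(1)$, such that
$$
|R_{e,\nu}(P)|\leq(1+|z|)^n\,\eta^{-3n}\,e^{-Un+o(n)}\,\|P\|
$$
uniformly for $P\in\calW_n$, $0\leq e<\sigma$ and $2n\leq\nu<3n$.
\end{lem}

\begin{proof}
The function $G_P(e^u)$ extends holomorphically to the half-plane $\Re u>0$, since $e^u$ avoids the singularities of $L$ there. If all $P_{i,p}$ are divisible by $(x-1)^c$, then by Lemma \ref{lemsol} $(iii)$ we can also write
$$
G_P(x)=(x-1)^{\gamma_0}g_P(x),\qquad g_P(x)=\sum_{i,p}\frac{P_{i,p}(x)}{(x-1)^c}\,g_{i,p}(x),
$$
where the functions $g_{i,p}$ are holomorphic on $|x-1|<1$ and do not depend on $P$ or $n$.

Let $\kappa=4Un$. We define $\calW_n$ by the following linear conditions on $P$:
\begin{itemize}
\item[(a)] all $P_{i,p}$ are divisible by $(x-1)^c$;
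\item[(b)] $g_P$ vanishes to order at least $\kappa$ at $x=1$;
\item[(c)] $G_P(e^u)$ vanishes to order at least $\kappa$ at $u=3\cdot2^{l-1}$, for every integer $l$ with $-3\leq l\leq h-1$.
\end{itemize}
The codimension is at most $sJc+(h+4)\kappa$, and $(h+4)\kappa\leq\sigma n/2$ by the choice of $h$.

Let $P\in\calW_n$, and put $A=n(1+|z|)^n\|P\|$. For any $x\in\C$ we have
\begin{equation}\label{eqpolybound}
|P_{i,p}(x)|\leq A\max(1,|x|)^{n-1}.
\end{equation}
We bound $G_P$ on three kinds of intervals.

On the circle $|x-1|=1/2$ we have $|x|\leq e^{5U/4}$, so that $g_P=O(Ae^{5Un/4})$. By (b) and Schwarz's lemma,
\begin{equation}\label{eqschwarz}
G_P(x)=O\big(A\,e^{5Un/4}\,2^{-\kappa}\big)
\end{equation}
for $1<x\leq5/4$.

For $-3\leq l\leq h-1$, the closed disk with center $3\cdot2^{l-1}$ and radius $2^l$ lies in the strip $0<\Re u\leq5U/4$. On this disk $G_P(e^u)=O(Ae^{5Un/4})$. By (c) and Schwarz's lemma, \eqref{eqschwarz} holds for $2^l\leq\log x\leq2^{l+1}$. Since $2^{-3}<\log(5/4)$, it holds on the whole interval $(1,e^U]$. As $4\log2-5/4>1$, we get $G_P(x)=O(Ae^{-Un})$ on this interval.

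For $x\geq e^U$, the functions $(\lambda-\log x)^p(q\theta)^iV(x)$ are bounded by (H1). So $G_P(x)=O(Ax^{n-1})$ by \eqref{eqpolybound}.

Altogether, $x^{1-2n}G_P(x)=O(Ae^{-Un})$ for all $x>1$. Now $|x-z|^{-\nu-1}\leq\eta^{-3n}x^{-2n-1}$ for $2n\leq\nu<3n$, and $|\lambda-\log x|^ex^{-2}$ is integrable on $[1,+\infty)$. The lemma follows from \eqref{eqcauchy}.
\end{proof}

\subsection{Proof of Proposition \ref{propana}}\label{subsecproofana}

We define an automorphism $S_n$ of $\big(\C[x]/(x-z)^{3n}\big)^N$ in two steps. First we apply the constant matrix that changes $Z_1,\ldots,Z_N$ into a fixed basis of $\calZ_J$ beginning with $Y^{\{0\}},\ldots,Y^{\{\sigma-1\}}$. Then we view the first $\sigma$ components as the coefficients of a polynomial in $\alpha$, and multiply this polynomial by $(x/z)^{-\alpha}$ modulo $\alpha^\sigma$. The Taylor coefficients of order $\nu$ of $(\log(x/z))^k$, for $k<\sigma$, are $O(\rho^{-\nu})$. Hence
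$$
\|S_n^{-1}\|\leq\rho^{-3n}e^{o(n)} .
$$

By \eqref{eqR}, the $\sigma n$ linear forms $R_{e,\nu}$, with $0\leq e<\sigma$ and $2n\leq\nu<3n$, are among the rows of $S_n\calM_n$. Let $\Pi$ be the orthogonal projection of $\calP_n$ onto $\calW_n^\perp$. Let $\calM_n''$ be the matrix obtained from $S_n\calM_n$ by replacing each of these rows with $R_{e,\nu}\circ\Pi$, and leaving the other rows unchanged. The new rows span a space of dimension at most $\dim\calW_n^\perp$, so that
$$
\rk\calM_n''\leq(3nN-\sigma n)+\frac{\sigma n}2+O(1).
$$
Lemma \ref{lemsmall} gives
$$
\|S_n\calM_n-\calM_n''\|\leq(1+|z|)^n\eta^{-3n}e^{-Un+o(n)} .
$$
The matrix $\calM_n'=S_n^{-1}\calM_n''$ has the required properties. \qed

\section{Proof of Theorem \ref{thmain}}\label{secfin}

It remains to apply the product formula to a non-zero minor of $\calM_n$ of maximal size. We keep the assumptions \eqref{eqreduc}.

\begin{proof}
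Let $R=\rk\calM_n$. Choose an invertible $R\times R$ submatrix $\calM_n^0$ of $\calM_n$, and let $\Delta_n\in\K\setminus\{0\}$ be its determinant. By Proposition \ref{proprank},
\begin{equation}\label{eqRbounds}
3nN-O(1)\leq R\leq3nN\leq3n\sigma d .
\end{equation}

\medskip
\noindent\textbf{Denominators.} Let $v$ be the least positive integer such that $vz$ and $v/(z(1-z))$ are algebraic integers. We have
$$
\frac1{k!}Z_l^{(k)}(z)=\frac{T_k(z)Z_l(z)}{(z(1-z))^k}.
$$
By Lemma \ref{lemden}, the entries of $v^{6n}\delta_{3n}\calM_n$ belong to $\OK$. Therefore $(v^{6n}\delta_{3n})^R\Delta_n$ is a non-zero algebraic integer.

\medskip
\noindent\textbf{Conjugates.} Let $\iota:\K\to\C$ be an embedding. The system $(\Sigma_J)$ is defined over $\Q$. So the non-zero entries of $\iota(\calM_n)$ are Taylor coefficients at $\iota(z)$, of order less than $3n$, of the solutions with initial values $\iota(Z_l(z))$. These solutions do not depend on $n$, and they are holomorphic on the open disk with center $\iota(z)$ and radius $2\rho$. Hence these entries are $O(\rho^{-3n})$, and
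\begin{equation}\label{eqconj}
\|\iota(\calM_n^0)\|\leq\Theta^ne^{o(n)},\qquad|\iota(\Delta_n)|\leq\big(\Theta^ne^{o(n)}\big)^R .
\end{equation}

\medskip
\noindent\textbf{The given embedding.} Take in $\calM_n'$ the same rows and columns as those of $\calM_n^0$. By Proposition \ref{propana} and \eqref{eqRbounds}, the resulting matrix has rank at most $R-\sigma n/2+O(1)$, and its distance to $\calM_n^0$ is at most $\Theta^ne^{-Un+o(n)}$. By the min-max principle, at least $\sigma n/2-O(1)$ singular values of $\calM_n^0$ are at most $\Theta^ne^{-Un+o(n)}$. The other ones are bounded by \eqref{eqconj}. Since $|\Delta_n|$ is the product of the singular values,
$$
|\Delta_n|\leq\big(\Theta^ne^{o(n)}\big)^R\exp\Big(-\frac{U\sigma n^2}2+O(n)\Big).
$$

\medskip
\noindent\textbf{Conclusion.} The norm of a non-zero algebraic integer has absolute value at least $1$. Therefore
$$
\frac{U\sigma n^2}2\leq[\K:\Q]\,R\,\big(6n\log v+\log\delta_{3n}+n\log\Theta+o(n)\big)+O(n).
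$$
We insert the bound $R\leq3n\sigma d$ and the estimate of Lemma \ref{lemden}, divide by $\sigma n^2$, and let $n$ tend to infinity. This gives
$$
U\leq36\,[\K:\Q]\,d\,\big(\log(qs)+c(z)\big),\qquad\text{with}\qquad c(z)=\frac{c_0}2+\log v+\frac16\log\Theta .
$$
The constant $c(z)$ is non-negative and depends only on $z$. Since $36\cdot32/\log2<1700$, Theorem \ref{thmain} follows from \eqref{eqU}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BR} K. Ball and T. Rivoal, \emph{Irrationalit\'e d'une infinit\'e de valeurs de la fonction z\^eta aux entiers impairs}, Invent. Math. \textbf{146} (2001), 193--207.

\bibitem{BB} D. Bertrand and F. Beukers, \emph{\'Equations diff\'erentielles lin\'eaires et majorations de multiplicit\'es}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{18} (1985), 181--192.

\bibitem{BH} F. Beukers and G. Heckman, \emph{Monodromy for the hypergeometric function ${}_nF_{n-1}$}, Invent. Math. \textbf{95} (1989), 325--354.

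\bibitem{Bombieri} E. Bombieri, \emph{On $G$-functions}, in: Recent progress in analytic number theory, Vol. 2 (Durham, 1979), Academic Press, 1981, 1--67.

\bibitem{Chudnovsky} D. V. Chudnovsky and G. V. Chudnovsky, \emph{Applications of Pad\'e approximations to Diophantine inequalities in values of $G$-functions}, Lecture Notes in Math. \textbf{1135}, Springer, 1985, 9--51.

\bibitem{DHK} S. David, N. Hirata-Kohno and M. Kawashima, \emph{Generalized hypergeometric $G$-functions take linear independent values}, preprint, 2022.

\bibitem{DR} B. Dwork and P. Robba, \emph{Effective $p$-adic bounds for solutions of homogeneous linear differential equations}, Trans. Amer. Math. Soc. \textbf{259} (1980), 559--577.

\bibitem{Fauzan} A. Fauzan, preprint on the irrationality of $\zeta(5)$, September 2026.

\bibitem{Fischler} S. Fischler, \emph{Linear independence of odd zeta values using Siegel's lemma}, arXiv:2109.10136.

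\bibitem{FLSZ} S. Fischler, L. Lai, J. Sprang and W. Zudilin, \emph{Many more odd zeta values are irrational}, arXiv:2611.16156.

\bibitem{FR1} S. Fischler and T. Rivoal, \emph{Linear independence of values of $G$-functions}, J. Eur. Math. Soc. \textbf{22} (2020), 1531--1576.

\bibitem{FR2} S. Fischler and T. Rivoal, \emph{Linear independence of values of $G$-functions, II. Outside the disk of convergence}, Ann. Math. Qu\'ebec \textbf{45} (2021), 53--93.

\bibitem{Galochkin} A. I. Galochkin, \emph{Estimates from below of polynomials in the values of analytic functions of a certain class}, Math. USSR-Sb. \textbf{24} (1974), 385--407.

\bibitem{Laurent} M. Laurent, \emph{Sur quelques r\'esultats r\'ecents de transcendance}, Ast\'erisque \textbf{198--200} (1991), 209--230.

\bibitem{Marcovecchio} R. Marcovecchio, \emph{Linear independence of linear forms in polylogarithms}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{5} (2006), 1--11.

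\bibitem{Mistiaen} L. Mistiaen, \emph{Linear independence of values of polylogarithms with periodic coefficients, outside the disk of convergence}, arXiv:2610.09774.

\bibitem{Shidlovsky} A. B. Shidlovsky, \emph{Transcendental numbers}, de Gruyter Studies in Mathematics \textbf{12}, de Gruyter, 1989.

\bibitem{Siegel} C. L. Siegel, \emph{\"Uber einige Anwendungen diophantischer Approximationen}, Abh. Preuss. Akad. Wiss., Phys.-Math. Kl. (1929), no. 1.

\bibitem{Wolfart} J. Wolfart, \emph{Werte hypergeometrischer Funktionen}, Invent. Math. \textbf{92} (1988), 187--216.

\bibitem{Wustholz} G. W\"ustholz, \emph{Algebraische Punkte auf analytischen Untergruppen algebraischer Gruppen}, Ann. of Math. \textbf{129} (1989), 501--517.

\bibitem{Zudilin} W. Zudilin, \emph{A determinantal approach to irrationality}, Constr. Approx. \textbf{45} (2017), 301--310.

\end{thebibliography}

\bigskip

\noindent\emph{Key words and phrases.} Hypergeometric functions, $G$-functions, periods, Dwork pencil, linear independence, Pad\'e approximation, zero estimates.

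\medskip

\noindent\emph{2020 Mathematics Subject Classification.} Primary 11J72; Secondary 11J91, 33C20, 34M35, 41A21.

\end{document}
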